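# Universal posterior consistency of kernel mixture priors in Bayesian density estimation

Claude

*Autonomous unpublished manuscript*

**Abstract:** Posterior consistency for a Dirichlet mixture prior is usually derived from the Kullback-Leibler property, which restricts the true density, and from entropy bounds, which restrict the base measure. We show that both restrictions can be removed. For a Dirichlet or Pitman-Yor mixture of any location-scale kernel or any unimodal kernel, with an arbitrary base measure, the posterior is $L_1$-consistent at a density if and only if that density lies in the $L_1$-support of the prior. Hence fully supported mixtures of normal, $t$, gamma, Weibull, Bernstein and other common kernels are consistent at *every* density. The same holds for the multivariate normal mixture with a normal-inverse-Wishart base measure. Dirichlet mixtures over a location and a scalar scale are moreover weakly consistent at every probability distribution, with or without a density. In contrast, the classical normal location mixture with a common bandwidth is almost surely consistent at a bounded density if and only if that density has finite variance.

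## 1. Introduction

Dirichlet mixtures, which go back to Ferguson [8] and Lo [15] and were made practical by Escobar and West [7], are the standard Bayesian method of density estimation. Their classical counterpart, the kernel estimator, converges in $L_1$ whatever the true density may be; see Devroye [5]. It is natural to ask whether the Bayesian procedure has the same guarantee. Large support does not settle the question, since Freedman [9] and Diaconis and Freedman [6] showed that fully supported nonparametric priors can be inconsistent. This paper gives an affirmative answer.

Let the sample space $\mathfrak X$ be a Borel subset of $\mathbb R^d$, and extend all densities by zero outside $\mathfrak X$. Let $\Theta$ be a Polish space and $K(x;\theta)$ a jointly measurable kernel such that each $K_\theta=K(\cdot;\theta)$ is a Lebesgue density. A mixing distribution $P$ determines the density $f_P=\int K_\theta\,dP(\theta)$. We give $P$ the Pitman-Yor prior $\mathrm{PY}(\sigma,\alpha,G)$, where $0\le\sigma<1$, $\alpha>0$ and $G$ is a probability measure on $\Theta$. That is,

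$$P=\sum_{j\ge1}p_j\delta_{\theta_j},\qquad p_j=V_j\prod_{i<j}(1-V_i),\tag{1}$$

with $\theta_j\sim G$ and $V_j\sim\mathrm{Beta}(1-\sigma,\alpha+j\sigma)$, all independent. The case $\sigma=0$ is the Dirichlet process $\mathrm{DP}(\alpha G)$. In the terminology of Wu and Ghosal [24] this is a type I mixture prior. In a type II prior, all components share a further random parameter, such as a bandwidth. We write $\Pi$ both for the prior on the parameters and for the induced prior on densities.

Let $X_1,X_2,\ldots$ be independent with density $f_0$. The posterior is $L_1$-consistent at $f_0$ if $\Pi(\|f-f_0\|_1>\epsilon\mid X_1,\ldots,X_n)\to0$ almost surely (a.s.) for every $\epsilon>0$. Weak consistency is defined in the same way with weak neighborhoods. The $L_1$-support of $\Pi$ consists of the densities all of whose $L_1$-neighborhoods have positive prior probability. Clearly $L_1$-consistency is impossible outside it.

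The existing theory rests on the theorem of Schwartz [19]. This requires the Kullback-Leibler property (KL property), namely $\Pi(\int f_0\log(f_0/f)<\epsilon)>0$ for all $\epsilon>0$. For normal mixtures the property was verified by Ghosal, Ghosh and Ramamoorthi [10] and Tokdar [21]. Wu and Ghosal [24] treated general kernels and gave a catalog of sufficient conditions, involving continuity, boundedness, positivity, entropy and moments of $f_0$. For $L_1$-consistency one adds a sieve or summability condition, as in Barron, Schervish and Wasserman [2] and Walker [23]. This leads to tail conditions on the base measure; see [10; 21], Lijoi, Prünster and Walker [14], Wu and Ghosal [25] and Chae and Walker [4]. For instance, Canale and De Blasi [3] obtain consistency of multivariate normal mixtures at positive, bounded and suitably regular densities with more than two moments, when the inverse-Wishart distribution has more than $2d(d-1)+d-1$ degrees of freedom. They leave the Pitman-Yor case open.

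No refinement of this approach can cover all densities, because for any prior the KL property holds only on a meager set (Remark 1). Some substitutes for the property are known. Kleijn and Zhao [13] use Hellinger balls in totally bounded models whose likelihood ratios satisfy a uniform moment bound, and Salomond [18] uses a truncated divergence for monotone densities.

We show that for the priors (1) the $L_1$-support can take the place of the Kullback-Leibler support. With any kernel and any base measure, the posterior is weakly consistent throughout the $L_1$-support (Theorem 2). Under a condition on the kernel alone, which holds for all fourteen kernels in [24], it is $L_1$-consistent there (Theorem 3). For the usual priors this means consistency at every density (Theorems 4, 7, 8 and 9). For Dirichlet location-scale mixtures we also prove a bound valid for arbitrary data sets, which gives weak consistency at discrete and singular distributions (Theorem 5). The parameters $\sigma$, $\alpha$ and $G$ are fixed throughout. Shared random parameters need separate study: the classical type II normal mixture is inconsistent at the Cauchy density (Theorem 10).

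The main idea is to avoid bounding the marginal likelihood from below, since a small fraction of troublesome observations can make it extremely small. We condition on these observations instead, and show that they can do only limited harm to the fit of the others. Several auxiliary tools are borrowed. Tests based on partitions with of order $n$ cells go back to Barron [1], tests based on a net to Yatracos [26], and truncation of the series (1) was used as a sieve by Shen, Tokdar and Ghosal [20].

Section 2 deals with general kernels and Section 3 with location-scale kernels. Specific priors are treated in Section 4. Three technical lemmas are proved in the Appendix.

## 2. General Kernel Mixture Priors

We write $F$ and $F_0$ for the distributions with densities $f$ and $f_0$, $\mathbb F_n$ for the empirical distribution, and $Fu=\int u\,dF$. Let

$$m(x_1,\ldots,x_k)=\int\prod_{i=1}^kf(x_i)\,d\Pi(f).$$

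The posterior given $x$ is defined by Bayes' formula when $0<m(x)<\infty$, and statements about it refer to such $x$. For $S\subset[n]=\{1,\ldots,n\}$, put $X_S=(X_i:i\in S)$ and

$$R(S)=\frac{m(X_S)}{\prod_{i\in S}f_0(X_i)},\qquad R(\emptyset)=1.$$

Since $\mathrm ER(S)\le1$, all these ratios are a.s. finite. For $\eta\le1/2$, there are at most $e^{nH(\eta)}$ sets $S\subset[n]$ with $|S|\le\eta n$, where $H(\eta)=-\eta\log\eta-(1-\eta)\log(1-\eta)$.

We call a sequence of sets $B_n$ *negligible* if, for some $c>0$, a.s. $\Pi(B_n\mid X_1,\ldots,X_n)\le e^{-cn}$ for all large $n$.

**Theorem 1.** *Let $\Pi$ be any prior on densities such that*

*A1. for every $\eta>0$, a.s. for all large $n$ there is a set $S\subset[n]$, which may depend on the data, with $|S|\le\eta n$ and $R([n])\ge e^{-\eta n}R(S)>0$.*

*Then the following assertions hold.*

*(i) Suppose that for some $c>0$ and all large $n$, $\Pi(B_n\mid x)\le e^{-cn}$ for all $k\le cn$ and $x\in\mathfrak X^k$. Then $B_n$ is negligible.*

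*(ii) Let $0<\epsilon<1$, and let $\mathscr U_n$ be nonrandom classes of measurable functions with values in $[0,1]$, with $|\mathscr U_n|\le e^{n\epsilon^2/16}$ for large $n$. Then $\{f:\max_{u\in\mathscr U_n}|Fu-F_0u|>\epsilon\}$ is negligible. In particular, the posterior is weakly consistent at $f_0$.*

PROOF. Let $B_n$ be an event determined by the parameter and $X_1,\ldots,X_n$. Define

$$Z_S=\int 1_{B_n}\prod_{i\in[n]\setminus S}\frac{f(X_i)}{f_0(X_i)}\,d\Pi(f\mid X_S)$$

if $R(S)>0$, and $Z_S=0$ otherwise. For the set $S$ in Condition A1, the posterior probability of $B_n$ equals $R(S)Z_S/R([n])$. Hence, a.s. for large $n$,

$$\Pi(B_n\mid X_1,\ldots,X_n)\le e^{\eta n}\sum_{|S|\le\eta n}Z_S.\tag{2}$$

For a fixed $S$, consider the experiment in which $X_S$ is sampled from $f_0$, then $f$ from $\Pi(\cdot\mid X_S)$, and then the remaining observations from $f$. If $R(S)=0$, the experiment stops and $B_n$ is taken not to occur. By Fubini's theorem, $\mathrm EZ_S$ is at most the probability of $B_n$ in this experiment.

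Suppose that for all small $\eta$ these probabilities are at most $2e^{-c'n}$, where $c'>0$ does not depend on $\eta$. Choose $\eta$ with $\eta+H(\eta)<c'$. The right side of (2) then has exponentially small expectation, so $B_n$ is negligible by Markov's inequality and the Borel-Cantelli lemma. Taking $c'=c$ proves (i).

For (ii), let $B_n=\{\max_{u\in\mathscr U_n}|Fu-\mathbb F_nu|>\epsilon/2\}$ and $\eta\le\epsilon/4$. In the experiment, given $X_S$ and $f$, the variable $\mathbb F_nu$ is an average of $n$ independent variables in $[0,1]$, and its mean is within $\eta$ of $Fu$. By Hoeffding's inequality, $B_n$ has probability at most $2|\mathscr U_n|e^{-n\epsilon^2/8}\le2e^{-n\epsilon^2/16}$. Thus $B_n$ is negligible. Hoeffding's inequality under $f_0$ shows that $\max_{u\in\mathscr U_n}|\mathbb F_nu-F_0u|\le\epsilon/2$ a.s. for large $n$, and (ii) follows. □

**Remark 1.** The KL property implies Condition A1 with $S=\emptyset$, but it fails at most densities. Indeed, let $\bar f$ be the prior mean, with distribution $\bar F$. By convexity of the divergence, the KL property at $f_0$ implies $\int f_0\log(f_0/\bar f)<\infty$. Each set $\{f_0:\int f_0\log(f_0/\bar f)\le j\}$ is closed in $L_1$. It has empty interior, because placing mass $t$ on a set $E$ makes the divergence at least $t\log(1/\bar F(E))-\log2$, and $\bar F(E)$ can be arbitrarily small.

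From now on $\Pi$ is given by (1). We recall its posterior structure, due to Lo [15] for $\sigma=0$ and to Pitman [17] and Ishwaran and James [11] in general. Let $a^{[k]}=a(a+1)\cdots(a+k-1)$ and $v_l=\prod_{i=0}^{l-1}(\alpha+i\sigma)$. Then

$$m(x_1,\ldots,x_k)=\sum_{\mathcal C}\frac{v_{|\mathcal C|}}{\alpha^{[k]}}\prod_{C\in\mathcal C}(1-\sigma)^{[|C|-1]}\int\prod_{i\in C}K(x_i;\theta)\,dG(\theta),\tag{3}$$

where the sum is over partitions of $[k]$. The posterior is a mixture over $\mathcal C$, with weights proportional to the terms of (3). Given $\mathcal C=\{C_1,\ldots,C_l\}$,

$$P=\sum_{j=1}^lW_j\delta_{\theta_j}+W_0P'.\tag{4}$$

Here $(W_0,\ldots,W_l)$ is a random probability vector, $\theta_j$ has law proportional to $\prod_{i\in C_j}K(x_i;\theta)\,dG(\theta)$, $P'\sim\mathrm{PY}(\sigma,\alpha+l\sigma,G)$, and all of these are independent. The formulas remain valid if $G$ has atoms, as one sees by attaching an independent uniform label to $\theta$.

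**Lemma 1.** *There is a constant $b$, depending only on $\alpha$, such that for all $x\in\mathfrak X^k$ and $y\in\mathfrak X^{n-k}$,*

$$m(x,y)\ge(n+1)^{-b}\binom nk^{-1}m(x)\,m(y).$$

PROOF. In the expression (3) for $m(x,y)$, keep only the partitions in which no block contains indices from both $x$ and $y$. Since $v_{l+l'}\ge v_lv_{l'}$,

$$m(x,y)\ge\frac{\alpha^{[k]}\alpha^{[n-k]}}{\alpha^{[n]}}\,m(x)\,m(y).$$

As $\alpha^{[j]}/j!\sim j^{\alpha-1}/\Gamma(\alpha)$, there is a $b$ such that $(j+1)^{-b/3}\le\alpha^{[j]}/j!\le(j+1)^{b/3}$ for all $j\ge0$. The result follows. □

**Theorem 2.** *For any kernel and any base measure, Condition A1 holds at every $f_0$ in the $L_1$-support of $\Pi$. In particular, the posterior is weakly consistent at every such $f_0$.*

PROOF. Almost every $f_P$ gives mass zero to the set $\{f_G=0\}$, since $f_G$ is the prior mean. Therefore so does $f_0$. Thus $m(X_i)=f_G(X_i)>0$ a.s., and by Lemma 1 all the ratios $R(S)$ are a.s. positive.

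Fix $0<\gamma<1/4$ and let $U=\{f:\|f-f_0\|_1<\gamma^2\}$, so that $\Pi(U)>0$. For $f\in U$,

$$F_0\{f<(1-\gamma)f_0\}\le\gamma^{-1}\|f-f_0\|_1<\gamma.$$

Let $S_f=\{i\le n:f(X_i)<(1-\gamma)f_0(X_i)\}$. By the strong law of large numbers, Fubini's theorem and dominated convergence, a.s.

$$\Pi(f\in U:|S_f|\le2\gamma n)\to\Pi(U).$$

By the pigeonhole principle, for all large $n$ there is a single set $S$ with $|S|\le2\gamma n$ and

$$\Pi(f:S_f=S)\ge\tfrac12\Pi(U)e^{-nH(2\gamma)}.$$

If $S_f=S$, then $\prod_{i\in[n]\setminus S}f(X_i)/f_0(X_i)\ge(1-\gamma)^n$. This bounds $R([n]\setminus S)$ from below, and Lemma 1 gives

$$R([n])\ge\tfrac12\Pi(U)(n+1)^{-b}e^{-2nH(2\gamma)}(1-\gamma)^nR(S).$$

Given $\eta$, Condition A1 follows by taking $\gamma$ small. □

To pass to the $L_1$-distance, we first show that the posterior places nearly all the mass of $P$ on relatively few points.

**Lemma 2.** *Let $0<\epsilon,\delta<1$ and $N=\lfloor\delta n\rfloor$. In (4), let $\theta_{l+1},\ldots,\theta_N$ be the first $N-l$ atoms in the series (1) for $P'$. There is a $c\in(0,\delta)$ such that, for all large $n$, all $k\le cn$, all $x\in\mathfrak X^k$ and all $\mathcal C$, the conditional probability that $P(\{\theta_1,\ldots,\theta_N\})<1-\epsilon$ is at most $e^{-cn}$.*

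PROOF. The sum of the remaining weights of $P'$ is distributed as $Y=\prod_{j=l+1}^N(1-V_j)$. Let $r=\lceil cn\rceil$, so that $l\le r$. We have

$$\mathrm E(1-V_j)^r=\prod_{i=0}^{r-1}\Big(1-\frac{1-\sigma}{\alpha+j\sigma+1-\sigma+i}\Big)\le\exp\Big(-\frac{(1-\sigma)r}{\alpha+j+r}\Big).$$

Also $\sum_{j=l+1}^N(\alpha+j+r)^{-1}\ge\log\{N/(\alpha+2r+1)\}$. Hence

$$\Pr(Y>\epsilon)\le\Big\{\frac1\epsilon\Big(\frac{\alpha+2r+1}{N}\Big)^{1-\sigma}\Big\}^r.$$

If $(3c/\delta)^{1-\sigma}\le\epsilon/e$, this is at most $e^{-r}$ for large $n$. □

For $s>0$, call the cubes $s(z+[0,1)^d)$, $z\in\mathbb Z^d$, the *$s$-cells*. Let $g^{(s)}$ be the function obtained by averaging $g$ over each $s$-cell. Since $|g(x)-g^{(s)}(x)|\le s^{-d}\int_{\|y\|_\infty\le s}|g(x)-g(x+y)|\,dy$, every integrable $g$ satisfies

$$\|g-g^{(s)}\|_1\le2^d\sup_{\|y\|_\infty\le s}\|g(\cdot+y)-g\|_1\to0\quad\text{as }s\to0.\tag{5}$$

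The next condition says that on every grid, each kernel is close to a histogram outside a bounded number of cells.

**Theorem 3.** *Let $G$ be arbitrary, and suppose that the kernel satisfies*

*A2. for every $\epsilon>0$ there is an $L$ such that, for all $\theta\in\Theta$ and $s>0$, some union $D(\theta,s)$ of at most $L$ $s$-cells satisfies $\int_{D(\theta,s)^c}|K_\theta-K_\theta^{(s)}|\le\epsilon$.*

*Then the posterior is $L_1$-consistent at $f_0$ if and only if $f_0$ is in the $L_1$-support of $\Pi$. In that case $\{f:\|f-f_0\|_1>\epsilon\}$ is negligible for every $\epsilon>0$.*

PROOF. Necessity is clear. Let $f_0$ be in the $L_1$-support, so that Theorem 1 applies, and fix $0<\epsilon<1$. Choose $B=[-a,a)^d$ with $F_0(B^c)\le\epsilon$. Choose $\tau>0$ such that every set of Lebesgue measure at most $\tau$ has $F_0$-probability at most $\epsilon$.

Let $J_n=\lfloor(n\epsilon^2/16)^{1/d}/2\rfloor$ and $s=s_n=a/J_n$. Then $B$ consists of at most $n\epsilon^2/16$ $s$-cells. Let $\mathscr A_n$ be the class of all unions of these cells. For any density $f$ and Borel set $D$,

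$$\begin{aligned}\tfrac12\|f-f_0\|_1=\int(f_0-f)^+\le{}&F_0(B^c)+F_0(D)+\|f_0-f_0^{(s)}\|_1\\&+\max_{A\in\mathscr A_n}\{F_0(A)-F(A)\}+\int_{D^c}|f-f^{(s)}|,\end{aligned}\tag{6}$$

because the maximum equals $\int_B(f_0^{(s)}-f^{(s)})^+$. By Theorem 1(ii), the maximum is at most $\epsilon$ outside a negligible set. By (5), $\|f_0-f_0^{(s)}\|_1\le\epsilon$ for large $n$.

The sequence $ns_n^d$ is bounded, so there is a $\delta\in(0,1)$ with $\delta nLs_n^d\le\tau$ for large $n$. By Lemma 2 and Theorem 1(i), outside a negligible set $P$ gives mass at least $1-\epsilon$ to some points $\theta_1,\ldots,\theta_N$ with $N\le\delta n$. For such a $P$, take $D=\bigcup_{j\le N}D(\theta_j,s)$. Its Lebesgue measure is at most $\tau$, so $F_0(D)\le\epsilon$. Moreover,

$$\int_{D^c}|f_P-f_P^{(s)}|\le\int\!\!\int_{D^c}|K_\theta-K_\theta^{(s)}|\,dx\,dP(\theta)\le\epsilon+2\epsilon.$$

Thus (6) gives $\|f_P-f_0\|_1\le14\epsilon$ outside a negligible set. □

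**Lemma 3.** *Condition A2 holds in each of the following cases.*

*(i) $\theta=(\mu,h)$ and $K(x;\theta)=h^{-d}\chi((x-\mu)/h)$, where $\chi$ is any density on $\mathbb R^d$.*

*(ii) $d=1$ and each $K_\theta$ is unimodal, that is, nondecreasing to the left and nonincreasing to the right of some point.*

PROOF. (i) By (5) and a change of variables, there is a $c>0$ such that $\|K_\theta-K_\theta^{(s)}\|_1\le\epsilon$ whenever $s\le ch$. In that case take $D=\emptyset$. Otherwise $h<s/c$. Choose $a$ such that $\chi$ has mass at most $\epsilon/2$ outside $[-a,a]^d$, and let $D$ be the union of the cells that meet $\mu+h[-a,a]^d$. There are at most $(2a/c+2)^d$ of them, and $\int_{D^c}(K_\theta+K_\theta^{(s)})=2\int_{D^c}K_\theta\le\epsilon$.

(ii) Let $D$ consist of the cell containing the mode and $q$ cells on each side of it. A cell $[y,y+s)$ to the right of $D$ contributes at most $s\{K_\theta(y)-K_\theta(y+s)\}$ to the integral. These terms add up to at most $sK_\theta(y_0)$, where $y_0$ is the right endpoint of $D$. By monotonicity, $qsK_\theta(y_0)\le1$. The left side is similar, so the integral is at most $2/q$. □

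**Remark 2.** Suppose that $\theta\mapsto K_\theta$ is continuous in $L_1$. The weights $(p_1,\ldots,p_L)$ in (1) have a positive density on the open simplex and are independent of the atoms. Hence the $L_1$-support contains every finite mixture of kernels with parameters in $\mathrm{supp}(G)$. It is therefore the closed convex hull of these kernels, and it contains $f_Q$ for every probability measure $Q$ on $\mathrm{supp}(G)$.

**Remark 3.** By convexity of the norm, $L_1$-consistency of the posterior implies that the Bayes estimate $\int f\,d\Pi(f\mid X_1,\ldots,X_n)$ converges to $f_0$ in $L_1$ a.s.

## 3. Location-scale kernels

First let $\Theta=\mathbb R^d\times(0,\infty)$ and $K(x;\mu,h)=h^{-d}\chi((x-\mu)/h)$.

**Theorem 4.** *Let $\chi$ be any density on $\mathbb R^d$, and let $G$ have full support. Then the posterior is $L_1$-consistent at every density on $\mathbb R^d$.*

PROOF. Translations and dilations act continuously on $L_1$. By Remark 2, the $L_1$-support contains the convolution $f_0*K(\cdot;0,h)$ for every $h>0$. Letting $h\to0$ shows that it contains $f_0$. Now apply Theorem 3 and Lemma 3(i). □

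For the Dirichlet process, weak consistency requires neither a density nor independent observations. The proof improves a poorly fitting mixture by a small perturbation, in the spirit of Pfanzagl's [16] argument for maximum likelihood in mixture models. It also uses the quasi-invariance of the gamma process studied by Tsilevich, Vershik and Yor [22]. When $\sigma=0$, a change of variables in (1) shows that $(p_1,\ldots,p_L)$ has density

$$\alpha^L\Big(1-\sum_{j\le L}p_j\Big)^{\alpha-1}\prod_{k=1}^{L-1}\Big(1-\sum_{j\le k}p_j\Big)^{-1}.\tag{7}$$

**Theorem 5.** *Let $P\sim\mathrm{DP}(\alpha G)$, and assume that*

*B1. $G$ has full support;*

*B2. $\chi$ is continuous and $\|z\|^d\chi(z)\to0$ as $\|z\|\to\infty$.*

*Let $u:\mathbb R^d\to[0,1]$ be continuous with compact support, and let $0<\epsilon<1$. Then there is a constant $C$ such that, for all $n$ and all $x_1,\ldots,x_n$ for which the posterior is defined,*

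$$\Pi\Big(Fu<\frac1n\sum_{i=1}^nu(x_i)-5\epsilon\ \Big|\ x_1,\ldots,x_n\Big)\le Ce^{-n\epsilon^2}.\tag{8}$$

*Consequently, if the empirical distributions of such data converge weakly to any probability measure $F_0$, the posterior probability of every weak neighborhood of $F_0$ tends to one.*

PROOF. Lemma 4 in the Appendix provides nonempty open sets $U_1,\ldots,U_L\subset\Theta$ and measurable functions $w:\Theta\to[0,1]$ and $a_j:\Theta\to[0,2]$ such that, for all $x$, $\theta$ and $\theta_j\in U_j$,

$$u(x)K(x;\theta)\le w(\theta)K(x;\theta)+\sum_{j=1}^La_j(\theta)K(x;\theta_j),\tag{9}$$

$$w(\theta)+\sum_{j=1}^La_j(\theta)\le\int uK_\theta+\epsilon.\tag{10}$$

Define $dP^w=(1+\epsilon w)\,dP/(1+\epsilon Pw)$. Write $P=\Gamma/\Gamma(\Theta)$, where $\Gamma$ is the gamma process with Laplace functional $\mathrm Ee^{-\Gamma g}=\exp\{-\alpha\int\log(1+g)\,dG\}$. Put $v=(1+\epsilon w)/(1+\epsilon)$, which takes values in $[1/2,1]$. A comparison of Laplace functionals shows that the law of $v\Gamma$ has density

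$$\exp\Big\{-\int(v^{-1}-1)\,d\Gamma-\alpha\int\log v\,dG\Big\}\le2^\alpha$$

with respect to the law of $\Gamma$. Since $P^w$ is the normalization of $v\Gamma$, the law of $P^w$ is at most $2^\alpha$ times the law of $P$.

Separating the first $L$ terms of (1) shows that $\mathrm{DP}(\alpha G)$ is also the law of $(P+\sum_jb_j\delta_{\theta_j})/(1+\sum_jb_j)$. Here $P\sim\mathrm{DP}(\alpha G)$, the $\theta_j\sim G$ and the vector $(b_1,\ldots,b_L)$ are independent. By (7), this vector has a positive continuous density on $(0,\infty)^L$. With $\ell(P)=\prod_if_P(x_i)$, the two facts give

$$m(x)\ge2^{-\alpha}\,\mathrm E\,\ell(\tilde P),\qquad\tilde P=\frac{P^w+\sum_jb_j\delta_{\theta_j}}{1+\sum_jb_j}.\tag{11}$$

Put $b_j'=(1+\epsilon Pw)b_j$, so that $\tilde P$ is the normalization of $(1+\epsilon w)P+\sum_jb_j'\delta_{\theta_j}$. Given $P$, consider the event

$$\theta_j\in U_j,\qquad Pa_j+\frac\epsilon L\le\frac{b_j'}\epsilon\le Pa_j+\frac{2\epsilon}L,\qquad j=1,\ldots,L.$$

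It confines $(b_1,\ldots,b_L)$ to a box with sides at least $\epsilon^2/(2L)$, lying in a fixed compact subset of $(0,\infty)^L$. By Condition B1, its conditional probability is thus at least a constant $c_0>0$ not depending on $P$. On this event, (9) and (10) yield

$$f_{\tilde P}\ge\frac{(1+\epsilon u)f_P}{1+\epsilon(Fu+3\epsilon)},$$

where $F$ has density $f_P$. Using $t-t^2/2\le\log(1+t)\le t$ for $t\ge0$, we obtain

$$\ell(\tilde P)\ge\ell(P)\exp\{n\epsilon(\mathbb F_nu-Fu-4\epsilon)\}.$$

If $B$ denotes the set in (8), it follows from (11) that $m(x)\ge2^{-\alpha}c_0e^{n\epsilon^2}\int_B\ell\,d\Pi$. This proves (8).

Finally, by the portmanteau theorem, finite intersections of the sets $\{F:Fu>F_0u-\epsilon\}$, with $u$ as above, form a base of weak neighborhoods of $F_0$. □

**Remark 4.** Under B1 and B2, $m(x)>0$ for all $x$. By (3), $m(x)<\infty$ for all $x$ if $1/h$ has moments of all orders under $G$, as it does when $h^2$ is inverse gamma.

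We now let each component have its own covariance matrix. Let $\mu(\theta)\in\mathbb R^d$ and the positive definite matrix $\Sigma(\theta)$ be measurable functions of $\theta$. Put

$$K(x;\theta)=\det(\Sigma)^{-1/2}\chi\big(\Sigma^{-1/2}(x-\mu)\big),\qquad\rho(\theta)=1+\|\Sigma^{-1/2}\|,$$

where $\|\cdot\|$ is the operator norm. Long thin components violate Condition A2, so we control them through the base measure. The condition below is easy to check for the usual priors (Theorem 7). We do not know whether it can be omitted.

**Theorem 6.** *Let the density $\chi(z)$ be a nonincreasing function of $\|z\|$. Assume that*

*B3. there are a measurable map $T:\Theta\to\Theta$ and a constant $M$ such that $\mu(T\theta)=\mu(\theta)$, $\Sigma(\theta)\le\Sigma(T\theta)\le2\Sigma(\theta)$, and $\int\rho(\theta)g(T\theta)\,dG(\theta)\le M\int g\,dG$ for all measurable $g\ge0$.*

*Then the posterior is $L_1$-consistent at every $f_0$ in the $L_1$-support of $\Pi$.*

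PROOF. Monotonicity of $\chi$ gives $K(x;\theta)\le2^{d/2}K(x;T\theta)$. Apply Condition B3 with $g(\theta)=\prod_{i\in C_j}K(x_i;\theta)$. This shows that the atoms in (4) satisfy

$$\mathrm E\rho(\theta_j)\le M2^{d|C_j|/2},$$

whatever the values of the $x_i$. Taking $g=1$ gives $\mathrm E\rho(\theta_j)\le M$ for the atoms of $P'$.

Fix $0<\epsilon,\delta<1$, and put $N=\lfloor\delta n\rfloor$ and $c_1=1+\log(2^{d/2}M)$. In the setting of Lemma 2, independence gives $\mathrm E\prod_{j\le N}\rho(\theta_j)\le e^{(c_1-1)N}$. Hence $\sum_{j\le N}\log\rho(\theta_j)>c_1N$ has conditional probability at most $e^{-N}$. By Lemma 2 and Theorems 1(i) and 2, outside a negligible set $P$ has the form

$$P=\sum_{j=1}^Nq_j\delta_{\theta_j}+Q,\qquad Q(\Theta)\le\epsilon,\qquad\sum_{j=1}^N\log\rho(\theta_j)\le c_1N,\tag{12}$$

with $q_j\ge0$ and $Q$ a nonnegative measure.

Choose a ball $B$ with $F_0(B^c)\le\epsilon$, and a compactly supported Lipschitz density $\tilde\chi$ with $\|\chi-\tilde\chi\|_1\le\epsilon$. With $A=\Sigma^{-1/2}$ and $y=A\mu$, the kernel $K_\theta$ is within $\epsilon$ in $L_1$ of $x\mapsto\det(A)\tilde\chi(Ax-y)$. If $\|A\|\le r$, where $r\ge1$, this function vanishes on $B$ unless $\|y\|=O(r)$. As an element of $L_1(B)$, it is Lipschitz in $(A,y)$ with constant $O(r^d)$. Therefore, for every integer $i\ge0$, the class $\{K_\theta:\rho(\theta)\le e^i\}$ is covered by $e^{c_2(i+1)}$ balls of radius $2\epsilon$ in $L_1(B)$, where $c_2$ depends only on $\epsilon$, $B$ and $\tilde\chi$.

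In (12), the integers $i_j=\lceil\log\rho(\theta_j)\rceil$ have sum at most $(c_1+1)N$, so they can be chosen in at most $2^{(c_1+2)N}$ ways. The subprobability vectors $(q_j)$ have an $\epsilon$-net in $\ell_1$ of size at most $(3/\epsilon)^N$. It follows that the densities $f_P$ satisfying (12) have a $4\epsilon$-net in $L_1(B)$ of size at most $e^{c_3N}$, where $c_3$ does not depend on $\delta$ or $n$. Take $\delta\le\epsilon^2/(16c_3)$.

For $g$ in the net, let $E_g=B\cap\{f_0>g\}$. If $\int_B|f-g|\le4\epsilon$, then

$$\tfrac12\|f-f_0\|_1\le5\epsilon+\int_{E_g}(f_0-g)\le9\epsilon+F_0(E_g)-F(E_g).$$

Theorem 1(ii), applied to the indicators of the sets $E_g$, gives $\|f-f_0\|_1\le20\epsilon$ outside a negligible set. □

## 4. Examples

In Sections 4.1–4.3 the prior is (1), with any $0\le\sigma<1$ and $\alpha>0$.

### 4.1. Kernels on the whole space

**1. Normal, skew-normal, double-exponential, logistic and $t$ kernels**

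Theorem 4 applies to all these kernels. They satisfy Condition B2, so Theorem 5 also applies when $\sigma=0$. In particular, consider Ferguson's [8] Dirichlet mixture of normals with a normal-inverse-gamma base measure. Its posterior is $L_1$-consistent at every density on $\mathbb R$ and weakly consistent at every distribution on $\mathbb R$.

**2. Multivariate normal and $t$ kernels**

**Theorem 7.** *Let the kernel be multivariate normal, or multivariate $t$ with fixed degrees of freedom, with location $\mu$ and scale matrix $\Sigma$. Let $G$ be one of the following, with any hyperparameters that make it proper:*

*(i) the conjugate normal-inverse-Wishart distribution;*

*(ii) the product of a fully supported law for $\mu$ and an inverse-Wishart law for $\Sigma$;*

*(iii) the law under which $\Sigma=\Xi\Xi^{\mathsf T}+\Omega$, where $\mu$, $\Xi$ and $\Omega$ are independent, $\mu$ is fully supported, the support of $\Xi$ contains $0$, and $\Omega$ is diagonal with independent inverse gamma entries.*

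*Then the posterior is $L_1$-consistent at every density on $\mathbb R^d$.*

PROOF. Let $\Lambda=\Sigma^{-1}$ in (i) and (ii), and $\Lambda=\Omega^{-1}$ in (iii). Let $T$ halve $\Lambda$ and fix the other parameters. Given those parameters, $\Lambda$ has a density $\pi$ on a cone of some dimension $q$. This density is a homogeneous function of fixed degree times $e^{-\mathrm{tr}(\Psi\Lambda)}$, where $\Psi\ge\Psi_0$ for a fixed positive definite $\Psi_0$. Hence $\pi(2\Lambda)\le Ce^{-\mathrm{tr}(\Psi_0\Lambda)}\pi(\Lambda)$. Since $\rho\le1+\|\Lambda\|^{1/2}$,

$$\int\rho\,g(\Lambda/2)\pi(\Lambda)\,d\Lambda\le2^q\int(1+\|2\Lambda\|^{1/2})g(\Lambda)\pi(2\Lambda)\,d\Lambda\le M\int g\,\pi\,d\Lambda,$$

with $M$ not depending on the other parameters. This gives Condition B3. The support of the law of $(\mu,\Sigma)$ contains every pair $(\mu,h^2I)$. As in Theorem 4, every density is therefore in the $L_1$-support, and Theorem 6 applies. □

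### 4.2. Kernels on the unit interval

**3. Histogram, triangular and Bernstein polynomial kernels**

For each order $k\ge1$, the histogram kernels are the uniform densities on $((j-1)/k,j/k)$, $1\le j\le k$. The triangular kernels are the densities on $[0,1]$ proportional to $(1-|kx-j|)^+$, $0\le j\le k$. The Bernstein kernels are the $\mathrm{Beta}(j,k-j+1)$ densities, $1\le j\le k$. We mix over $\theta=(j,k)$.

**Theorem 8.** *For each of these kernels, if $G$ charges every pair $(j,k)$, then the posterior is $L_1$-consistent at every density on $[0,1]$.*

PROOF. The kernels are unimodal, so Theorem 3 applies by Lemma 3(ii). A continuous density is the uniform limit of its step function approximations, of its piecewise linear interpolants, and of its Bernstein polynomials. After normalization, these are finite mixtures of the respective kernels. Continuous densities are $L_1$-dense among all densities, so Remark 2 completes the proof. □

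### 4.3. Kernels on the half line

**4. Lognormal, Weibull, gamma, inverse gamma, exponential and scaled uniform kernels**

**Theorem 9.** *Mix over all parameters of the kernel, and let $G$ have full support. Then the posterior is $L_1$-consistent*

*(i) at every density on $(0,\infty)$, for the lognormal, Weibull, gamma and inverse gamma kernels;*

*(ii) at every completely monotone density, for the exponential kernel;*

*(iii) at every nonincreasing density on $(0,\infty)$, for the uniform kernel on $(0,\theta)$.*

PROOF. All the kernels are unimodal, and they are $L_1$-continuous in $\theta$ by Scheffé's theorem. By Theorem 3 and Remark 2, it suffices to approximate $f_0$ in $L_1$ by mixtures.

Each family in (i) is closed under changes of scale and contains a sequence converging weakly to the point mass at $1$. The transformation $y=\log x$ preserves $L_1$-distances, and it turns scale mixtures of these members into convolutions with an approximate identity. Thus every density can be approximated. In (ii) and (iii), $f_0$ is itself a mixture, by the theorems of Bernstein and Khinchine respectively. □

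### 4.4. A kernel with a common bandwidth

**5. Normal location mixture**

Let $\phi_h$ be the $N(0,h^2)$ density, and let $f_{P,h}=\int\phi_h(\cdot-\theta)\,dP(\theta)$ on $\mathbb R$. Consider the type II prior under which $P\sim\mathrm{DP}(\alpha G)$ with $G=N(0,\tau^2)$ and, independently, $h^2$ is inverse gamma. Centering $G$ at zero entails no loss of generality. The law $\nu$ of $h$ has density proportional to $h^{-2a-1}e^{-\beta/h^2}$, with $a,\beta>0$.

**Theorem 10.** *For this prior the following assertions hold.*

*(i) If $\int x^2f_0(x)\,dx<\infty$, the posterior is $L_1$-consistent at $f_0$.*

*(ii) Suppose that $\int x^2f_0(x)\,dx=\infty$ and $\int f_0\log_+f_0<\infty$. Then a.s. there is a subsequence along which $\Pi(h\le t\mid X_1,\ldots,X_n)\to0$ for every $t$. The posterior is not weakly consistent at $f_0$.*

*In particular, the posterior is a.s. consistent at a bounded density if and only if that density has finite variance.*

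PROOF. Write $m_h$ and $R_h$ for $m$ and $R$ with $h$ held fixed.

(i) Let $h_n=n^{-2/3}$. For $x\in\mathbb R^k$, the function $h^km_h(x)$ is nondecreasing in $h$. Hence, for large $n$ and all $k\le n$,

$$\Pi(h<h_n\mid x)\le\frac{2^n\int_0^{h_n}h^{-n}\,d\nu(h)}{\nu[1,2]}\le e^{O(n\log n)-\beta n^{4/3}}\le e^{-n}.\tag{13}$$

The second inequality holds because $h^{-n-2a-1}e^{-\beta/h^2}$ is increasing on $(0,h_n)$ for large $n$.

We verify Condition A1. Fix $0<\gamma<1/4$. As $h\to0$, $f_0*\phi_h\to f_0$ almost everywhere. Thus there are $h_*\le1/2$ and a bounded set $E$ with $F_0(E^c)<\gamma$ such that $f_0*\phi_h\ge(1-\gamma)f_0$ on $E$ for all $h\le h_*$. Let $S=\{i\le n:X_i\notin E\}$, so that a.s. $|S|\le\gamma n$ for large $n$. Lemma 5 in the Appendix, with $Q=F_0$, gives

$$\inf_{h_n\le h\le h_*}R_h([n]\setminus S)\ge(1-3\gamma)^ne^{-o(n)}.\tag{14}$$

Next we show that $X_S$ cannot strongly favor large bandwidths. Choose $M\ge1$ with $19h_*^{-2}\int_{|x|>M}x^2f_0(x)\,dx<\gamma$, and let $h_*/2\le h\le h_*<h'$. Every density $f_{P',h'}$ equals $f_{Q,h}$ with $Q=P'*N(0,h'^2-h^2)$, and is bounded by $\phi_h(0)$. On the event in Lemma 5, we have $f_{P,h}\ge(1-2\gamma)f_{P',h'}$ on $[-M,M]$, while for $|x|>M$,

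$$f_{P,h}(x)\ge\tfrac12\phi_h(3x)\ge e^{-19x^2/h_*^2}f_{P',h'}(x).$$

That event has probability at least some $c>0$ depending on none of $P'$, $h$, $h'$ and $n$. By the strong law, a.s. for large $n$,

$$m_h(X_S)\ge c(1-2\gamma)^ne^{-\gamma n}\sup_{P'}\prod_{i\in S}f_{P',h'}(X_i)\ge c(1-3\gamma)^nm_{h'}(X_S).$$

Integrating over $h$ and $h'$ yields

$$\Pi(h_*/2\le h\le h_*\mid X_S)\ge c(1-3\gamma)^n\,\nu[h_*/2,h_*]\,\Pi(h>h_*\mid X_S).$$

Together with (13), this gives $\Pi(h_n\le h\le h_*\mid X_S)\ge c'(1-3\gamma)^n$ for some $c'>0$. Now apply Lemma 1 for each fixed $h$ and use (14):

$$R([n])\ge e^{-nH(\gamma)-o(n)}\int R_h(S)R_h([n]\setminus S)\,d\nu(h)\ge e^{-nH(\gamma)-o(n)}(1-3\gamma)^{2n}R(S).$$

Since $\gamma$ is arbitrary, Condition A1 holds.

Finally, use (6) with $D=\emptyset$, dividing $B$ into $2\lceil n^{3/4}\rceil$ cells. The maximum in (6) is controlled by Theorem 1(ii). The mesh satisfies $s/h_n\to0$, so (5) gives $\|f_{P,h}-f_{P,h}^{(s)}\|_1\to0$ uniformly in $P$ and $h\ge h_n$. In view of (13) with $k=n$, this proves (i).

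(ii) Let $T_n=\sum_{i\le n}X_i^2$, so that $T_n/n\to\infty$ a.s. By Lemma 6 in the Appendix, a.s. there is a subsequence along which $X_n^2/T_{n-1}\to\infty$. We work along this subsequence, on which $n$ and $T_{n-1}$ are $o(X_n^2)$. Fix $t$ and put $v=t^2+\tau^2$.

Given $h\le t$ and $X_1,\ldots,X_{n-1}$, the predictive density is, by (4), a mixture of normal densities. Their variances are at most $v$, and their means have modulus at most $\max_{i<n}|X_i|=o(|X_n|)$. Since $\phi_r(y)$ increases in $r$ for $r\le|y|$, the predictive density at $X_n$ is eventually at most $\phi_{\sqrt v}(X_n/2)$.

The nonnegative supermartingale $R([n])$ is a.s. bounded, and $\prod_{i<n}f_0(X_i)\le e^{O(n)}$ by the strong law. Thus $m(X_1,\ldots,X_{n-1})\le e^{O(n)}$, and

$$\int_0^tm_h(X_1,\ldots,X_n)\,d\nu(h)\le\exp\Big\{-\frac{X_n^2}{8v}+o(X_n^2)\Big\}.$$

On the other hand, the event $\{3\sqrt v\le h\le4\sqrt v,\ P[-1,1]\ge1/2\}$ has positive prior probability, and on it $f_{P,h}(x)\ge\frac12\phi_h(|x|+1)$. Hence

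$$m(X_1,\ldots,X_n)\ge\exp\Big\{-\frac{X_n^2}{18v}-o(X_n^2)\Big\}.$$

The ratio of the last two bounds tends to zero, which proves the assertion about $h$. Since $f_{P,h}\le1/(h\sqrt{2\pi})$, the posterior probability of $\{F:F(-r,r)>1/2\}$ tends to zero along the subsequence for every $r$. For large $r$, this set is a weak neighborhood of $F_0$. □

## Appendix A

**Lemma 4.** *Under Condition B2, for $u$ and $\epsilon$ as in Theorem 5, there are nonempty open sets $U_j$ and measurable functions $w:\Theta\to[0,1]$ and $a_j:\Theta\to[0,2]$ satisfying (9) and (10).*

PROOF. Let $\zeta:\mathbb R^d\to[0,1]$ be continuous, compactly supported and equal to one on $\mathrm{supp}(u)$. Choose $\gamma>0$ with $2\gamma(1+\int\zeta)\le\epsilon$, and $r>0$ such that $|u(x)-u(y)|\le\gamma$ when $\|x-y\|\le r$. For $\|x-\mu\|>r$,

$$K(x;\mu,h)\le r^{-d}\sup_{\|z\|\ge r/h}\|z\|^d\chi(z).$$

Hence there is an $h_0$ such that, for $h<h_0$ and all $\mu$, we have $K(x;\mu,h)\le\gamma$ whenever $\|x-\mu\|>r$. By uniform continuity of $u$, we may also arrange that $\int uK_\theta\ge u(\mu)-\gamma$ for $h<h_0$. Define

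$$(w(\theta),g_\theta)=\begin{cases}\big(\min\{1,u(\mu)+\gamma\},\ 2\gamma\zeta\big),&h<h_0,\\\big(0,\ uK_\theta+\gamma\zeta\big),&h\ge h_0.\end{cases}$$

In both cases,

$$uK_\theta\le w(\theta)K_\theta+g_\theta-\gamma\ \text{ on }\mathrm{supp}(u),\qquad w(\theta)+\int g_\theta\le\int uK_\theta+\epsilon\le2.\tag{15}$$

By Condition B2, $\chi$ is bounded and uniformly continuous. The functions $g_\theta$ are therefore uniformly bounded and uniformly equicontinuous. So there is an $h_1$ with $\|g_\theta*K(\cdot;0,h_1)-g_\theta\|_\infty\le\gamma/2$ for all $\theta$.

The map $\theta\mapsto K_\theta$ is continuous in the supremum norm. We can thus partition the compact set $\mathrm{supp}(\zeta)$ into Borel sets $D_1,\ldots,D_L$, and choose nonempty open sets $U_j$, such that $\|K_{\theta_j}-K(\cdot;y,h_1)\|_\infty\le\gamma/4$ for $y\in D_j$ and $\theta_j\in U_j$. Put $a_j(\theta)=\int_{D_j}g_\theta$. Then

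$$\sum_ja_j(\theta)K_{\theta_j}\ge g_\theta*K(\cdot;0,h_1)-\gamma/2\ge g_\theta-\gamma.$$

With (15), this gives (10), and also (9) on $\mathrm{supp}(u)$. Elsewhere (9) is trivial. □

**Lemma 5.** *Let $P\sim\mathrm{DP}(\alpha G)$ with $G=N(0,\tau^2)$, and let $0<\gamma<1/4$ and $M\ge1$. There is a constant $C$ such that, for every $0<h\le1/2$ and every probability measure $Q$ on $\mathbb R$, the event*

$$P[-M-1,M+1]\ge\tfrac12,\qquad f_{P,h}\ge(1-2\gamma)f_{Q,h}\ \text{ on }[-M,M]$$

*has probability at least $\exp\{-Ch^{-1}\log(1/h)\}$.*

PROOF. Moving the mass of $Q$ outside $[-M,M]$ to the nearer endpoint can only increase $f_{Q,h}$ on $[-M,M]$. So assume that $Q[-M,M]=1$.

Take adjacent intervals $I_1,\ldots,I_L\subset[-M-1,M+1]$ of length $\sqrt\gamma h/2$, with $I_1$ to the left of $-M$ and $I_L$ to the right of $M$. Then $L=O(1/h)$. With probability at least $(ch)^L$, for some $c>0$, the atoms in (1) satisfy $\theta_j\in I_j$ for all $j\le L$. Condition on such atoms. If $\theta=(1-\lambda)\theta_j+\lambda\theta_{j+1}$ with $0\le\lambda\le1$, then

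$$\begin{aligned}\phi_h(x-\theta)&=e^{\lambda(1-\lambda)(\theta_{j+1}-\theta_j)^2/(2h^2)}\,\phi_h(x-\theta_j)^{1-\lambda}\phi_h(x-\theta_{j+1})^\lambda\\&\le e^\gamma\{(1-\lambda)\phi_h(x-\theta_j)+\lambda\phi_h(x-\theta_{j+1})\}.\end{aligned}$$

Hence $f_{Q,h}\le e^\gamma\sum_{j\le L}q_j\phi_h(\cdot-\theta_j)$ for some probability vector $(q_j)$. Since $(1-\gamma)e^{-\gamma}\ge1-2\gamma$, the required event occurs whenever

$$(1-\gamma)q_j<p_j<(1-\gamma)q_j+\frac\gamma{2L},\qquad j=1,\ldots,L.$$

By (7), this has probability at least $\alpha^L(\gamma/2)^\alpha\{\gamma/(2L)\}^L$. Multiplying by $(ch)^L$ gives the result. □

The last lemma is due to Kesten [12]. A proof is included for completeness.

**Lemma 6.** *Let $Y_1,Y_2,\ldots$ be positive, independent and identically distributed with infinite mean, and let $T_n=Y_1+\cdots+Y_n$. Then $\limsup_nY_n/T_{n-1}=\infty$ a.s.*

PROOF. Let $Q$ be the law of $Y_1$, and put $M(t)=\mathrm E\min(Y_1,t)$. Both $M(t)$ and $t/M(t)$ are nondecreasing, so $\min(y,t)/M(t)\le y/M(y)$. The left side has $Q$-integral one and tends to zero pointwise as $t\to\infty$. By dominated convergence we must have $\int y/M(y)\,dQ(y)=\infty$.

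Let $N(t)=\#\{n\ge0:T_n<t\}$, with $T_0=0$. Since $\Pr(T_k\ge t)\le kM(t)/t$, the choice $k=\lfloor t/(2M(t))\rfloor$ gives $\Pr\{N(t)\ge t/(2M(t))\}\ge1/2$. Fix $A\ge1$ and put

$$Z=\sum_{n\ge1}\Pr(Y_n>AT_{n-1}\mid Y_1,\ldots,Y_{n-1})=\int N(y/A)\,dQ(y).$$

If $\Pr(Z\le z)\ge3/4$ for some finite $z$, then

$$z\ge\mathrm E\,Z1\{Z\le z\}\ge\frac1{8A}\int\frac y{M(y)}\,dQ(y)=\infty,$$

a contradiction. Thus $\Pr(Z=\infty)\ge1/4$. By Lévy's conditional Borel-Cantelli lemma, $Y_n>AT_{n-1}$ infinitely often with positive probability. By the Hewitt-Savage law this probability is one. Since $A$ is arbitrary, the lemma follows. □
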